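\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{cns}[equation]{Construction}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{notn}[equation]{Convention}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\unit}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Hm}{\mathrm{H}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
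\newcommand{\cG}{\mathscr{G}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\isoto}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Db}{D_b}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\DPerm}{DPerm}
\DeclareMathOperator{\kos}{kos}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Val}{Val}

\title{Valuations in motivic tt-geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

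\begin{document}

\begin{abstract}
We prove that geometric motives with finite coefficients over the residue field of an algebraically closed valued field are a Verdier localization of those over the field itself.
It follows that the Balmer spectrum of motives over an algebraically closed field is stratified by the valuations of that field, and that over any uncountable field~$\FF$ it has $2^{|\FF|}$ points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Specialization}

Let $V$ be a valuation ring with fraction field~$\FF$ and residue field~$k$, and let $\ell$ be a prime invertible in~$V$.
Many invariants can be specialized from~$\FF$ to~$k$.
This works best in the absence of inertia.

\begin{defn}
We call $V$ \emph{inertia-free} if it is henselian and every finite extension of~$\FF$ is the generic fiber of a finite \'etale $V$-algebra.
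\end{defn}

Every valuation ring of an algebraically closed field is inertia-free.
So are the convex valuation rings of a real closed field, and the ring of Puiseux series over a field of characteristic zero.

For such~$V$, the fields $\FF$ and~$k$ have the same absolute Galois group, and specialization of \'etale sheaves is an equivalence.
For motives with rational coefficients, the nearby cycles functor~\cite{Ayo07} is far from an equivalence, because varieties acquire new algebraic cycles upon reduction.
It is, however, conjectured to be conservative.

\subsection{Localization}

Voevodsky's (Nisnevich) motives with finite coefficients behave in a third way.
We write $(-)^\omega$ for compact objects and $(-)^\natural$ for idempotent completion.

\begin{thrm}
\label{thm:main}
Let $V$ be inertia-free.
There is a canonical tt-functor $\Psi_V$ from $\DM(\FF;\ZZ/\ell)^\omega$ to $\DM(k;\ZZ/\ell)^\omega$ that sends $M(X_\FF)$ to~$M(X_k)$ for $X$ smooth and proper over~$V$.
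It induces an equivalence
\[
\bigl(\DM(\FF;\ZZ/\ell)^\omega/\ker\Psi_V\bigr)^\natural\isoto\DM(k;\ZZ/\ell)^\omega .
\]
\end{thrm}

There is no restriction on the rank of~$V$, and mixed characteristic is allowed.
For example, motives over~$\bar\FF_q$ are a localization of motives over~$\bar\QQ$ for every prime $q\neq\ell$.
In concrete terms, a cycle modulo~$\ell$ on~$X_k$ need not lift to~$X_\FF$, but it always lifts to some motive $M\to M(X_\FF)$ with the same specialization.

In rank one the kernel comes from a Grothendieck topology (Theorem~\ref{thm:rank-one}).
Its covers are the \'etale maps that are surjective on points with values in henselian valued extensions of~$\FF$.
The closest earlier results concern two other topologies.
One obtains \'etale motives by inverting the Bott element~$\tau$ (Levine~\cite{Lev00}, Haesemeyer--Hornbostel~\cite{HH05}), and real \'etale motives by inverting~$\rho$ (Bachmann~\cite{Bac18}; see also~\cite{ES21}).
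Theorem~\ref{thm:main} is a non-archimedean counterpart of these.
It differs from them in two ways: the quotient is again a full category of motives, and the localization does not change the motivic cohomology of the point.

\subsection{Motivic tt-geometry}

A central open problem in motivic tt-geometry is to describe the Balmer spectrum~\cite{Bal05}
\[
\cS(\FF):=\Spc\bigl(\DM(\FF;\ZZ/\ell)^\omega\bigr).
\]
Spectra are known for several subcategories.
These include Artin motives~\cite{BG25a,BG25b}, motives of real quadrics~\cite{Sch26}, and Tate and Artin--Tate motives, first over algebraically closed and real closed fields~\cite{Gal19,BG22} and now over all fields~\cite{SS26}.
In $\cS(\FF)$ itself, Schemeil and Sparks~\cite{SS26} identify the open subset where $\tau$ or~$\rho$ is invertible, and Vishik~\cite{Vis24,Vis25} constructs the isotropic points.
Gallauer~\cite[\S\,10]{Gal25} shows by means of periods that the isotropic points are far from exhausting the space.
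That article was the starting point for ours.

Over an algebraically closed field these results see very little.
The Artin--Tate spectrum has two points, the open subset just mentioned consists of the \'etale point~$\cP_\et$, and all isotropic points coincide.
Suslin rigidity might even suggest that $\cS(\FF)$ does not depend on the algebraically closed field~$\FF$.
In fact it records the valuations of~$\FF$.

Let $\Val(\FF)$ be the set of valuation rings of~$\FF$ containing~$1/\ell$, including $\FF$ itself, and let $k_V$ denote the residue field of~$V$.
If $\FF$ is algebraically closed then Theorem~\ref{thm:main} gives, for each $V\in\Val(\FF)$, a homeomorphism
\[
\psi_V\colon\cS(k_V)\isoto U_V\subseteq\cS(\FF)
\]
onto an intersection of quasi-compact opens.
We define the \emph{core} $\cS^\circ(\FF)$ as the set of points other than~$\cP_\et$ that lie in no $U_V$ with $V\neq\FF$.

\begin{thrm}
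\label{thm:strata}
Let $\FF$ be algebraically closed, of characteristic different from~$\ell$.
\begin{enumerate}
\item We have $U_V\subseteq U_{V'}$ if and only if $V\subseteq V'$.
If $V$ and $V'$ are incomparable then $U_V\cap U_{V'}=\{\cP_\et\}$.
\item The maps $\psi_V$ give a decomposition of the underlying set
\[
\cS(\FF)=\{\cP_\et\}\ \sqcup\coprod_{V\in\Val(\FF)}\cS^\circ(k_V).
\]
\item The core $\cS^\circ(\FF)$ contains all closed points of~$\cS(\FF)$.
In particular, none of the pieces above is empty.
\end{enumerate}
\end{thrm}

\begin{cor}
\label{cor:intro}
All fields below have characteristic different from~$\ell$.
\begin{enumerate}
\item For every uncountable field~$\FF$, the space $\cS(\FF)$ has cardinality~$2^{|\FF|}$.
\item If $\FF$ is algebraically closed of characteristic zero then $\Aut(\FF)$ acts faithfully on~$\cS(\FF)$.
\item For every algebraically closed field~$k$ with $|k|\leq|\CC|$, the space $\cS(k)$ is a proper pro-open subspace of~$\cS(\CC)$.
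This includes $k=\CC$.
\end{enumerate}
\end{cor}

The first statement is due to Vishik~\cite[Example~5.14]{Vis24} for $\FF=\RR$ and $\ell=2$.
We do not determine the cores, so Theorem~\ref{thm:strata} falls short of a complete description of the spectrum (Remark~\ref{rmk:core}).

\subsection{Contents}

Sections~\ref{sec:tubes} and~\ref{sec:reduction} construct~$\Psi_V$ by showing that every compact motive over~$\FF$ extends uniquely to a dualizable motive over~$V$.
For \'etale sheaves this has a precedent in~\cite[Theorem~4.1]{HS23}, and there are related results for nearby cycles and rigid analytic motives in~\cite{Ayo07,AGV22}.
We test on valuation rings as in~\cite{EHIK21a} and then use Kuhlmann's structure theorems, following the approach to local uniformization in~\cite{KK09}.

The proof that $\Psi_V$ is a localization has two steps.
Section~\ref{sec:points} shows that the defect of full faithfulness vanishes on henselian valued fields.
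The reason is F.\,K.\,Schmidt's theorem that a field with two independent henselian valuations is separably closed.
Section~\ref{sec:descent} shows that descent for the corresponding topology can be enforced by killing \emph{compact} objects.
Here we use Balmer and Gallauer's description of the spectrum of permutation modules, and a variant of their Koszul objects~\cite{BG25a}.
The two steps are combined in Section~\ref{sec:localization}, and Section~\ref{sec:strata} deduces the results on spectra.

\subsection{Conventions}

All schemes are quasi-compact and quasi-separated, and $\ell$ is invertible on them.
We write $\DM(S)$ for modules in~$\SH(S)$ over Spitzweck's ring spectrum~$\Hm\ZZ/\ell$~\cite{Spi18}, and $\DM(S)^\vee$ for the dualizable objects.
Over a field this is Voevodsky's category~\cite{CD15}.
For $E\in\DM(S)$ and an $S$-scheme~$T$ we put
\[
\Hm^{a,b}(E)=\hom(\unit,E(b)[a]),\qquad E^{a,b}(T)=\Hm^{a,b}(E_T),\qquad \Hm^{a,b}(T)=\unit^{a,b}(T).
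\]
A unit~$x$ defines a class $[x]\in\Hm^{1,1}$, and a primitive $\ell$-th root of unity defines $\tau\in\Hm^{0,1}$.
We write $\map$ for mapping spectra and $\Loc$ for the localizing subcategory generated.
Rings often stand for their spectra.
We use the following facts.

\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item\label{M:six}
$\DM$ has the six operations and satisfies smooth and proper base change, localization, homotopy invariance, cdh descent and continuity~\cite{Ayo07,CD19}, \cite[Appendix~C]{Hoy14}.
Direct images preserve colimits.
\item\label{M:milnor}
$\DM$ sends Milnor squares to cartesian squares~\cite{EHIK21b}.
In particular, if $\gp$ is a prime in a valuation ring~$W$ then $\DM(W)\simeq\DM(W_\gp)\times_{\DM(\kappa(\gp))}\DM(W/\gp)$.
\item\label{M:gabber}
An integral variety over a perfect field has an alteration of degree prime to~$\ell$ that is the complement of a strict normal crossings divisor in a smooth projective variety (Gabber, \cite[Theorem~2.1]{IT14}).
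Twists of motives of smooth projective varieties therefore generate.
Over any field, the compact objects are the dualizable ones~\cite{Bon11,CD15}.
\item\label{M:BL}
For a smooth (simplicial) scheme~$X$ over a field, the map from $\Hm^{a,b}(X)$ to $\Hm^a_\et(X;\mu_\ell^{\otimes b})$ is bijective for $a\leq b$ and injective for $a=b+1$.
For a field $K\supset\mu_\ell$ we have $\Hm^{*,*}(K)=(K^M_*(K)/\ell)[\tau]$~\cite{Voe11}.
\item\label{M:transfer}
If $h\colon\Spec(K')\to\Spec(K)$ is a finite field extension of degree prime to~$\ell$ then $\unit\to h_*\unit$ is split by the transfer.
\end{enumerate}

A field is \emph{$\ell$-special} if all its finite extensions have $\ell$-power degree.
Such a field is perfect and contains~$\mu_\ell$, and its relatively algebraically closed subfields are again $\ell$-special.
Every field~$K$ has an \emph{$\ell$-special closure}~$K'$, which is a union of finite extensions of degree prime to~$\ell$.
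By~\ref{M:transfer}, $E^{*,*}(K)\to E^{*,*}(K')$ is injective for every $E\in\DM(K)$, and base change to~$K'$ is conservative.

An \emph{extension} of a valuation ring~$V$ is a valuation ring dominating it.
The value group is denoted by~$\Gamma_V$.
Our reference for valuations is~\cite{EP05}.
By \emph{Schmidt's theorem} we mean that a field with two independent non-trivial henselian valuation rings is separably closed~\cite[Theorem~4.4.1]{EP05}.

\section{Tubes}
\label{sec:tubes}

We need a small amount of non-archimedean geometry, which we express through the six operations.

\begin{notn}
In this section $V$ is any valuation ring of rank one, with fraction field~$\FF$ and residue field~$k$.
We fix $0\neq\pi\in\gm_V$.
\end{notn}

\begin{cns}
\label{cns:tube}
Let $u\colon T\to S$ be a morphism of $V$-schemes, where $T$ lies over~$\FF$, and let $N\in\DM(T)$.
With $i\colon S_k\to S$ and $s\colon S_k\to\Spec(k)$ the obvious maps, we set
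\[
\chi(T/S;N):=s_*i^*u_*N\in\DM(k).
\]
One may think of this as the cohomology of the part of~$T^{\mathrm{an}}$ that reduces into~$S_k$.
It is contravariant in~$T/S$, and we omit pullbacks of~$N$ from the notation.
The following properties come from~\ref{M:six}.
\begin{enumerate}[label=(T\arabic*),leftmargin=*]
\item\label{T:proper} If $u$ factors through a proper or integral map $S'\to S$ then $\chi(T/S;N)\cong\chi(T/S';N)$.
\item\label{T:zar} The functor $U\mapsto\chi(u^{-1}(U)/U;N)$ is a Zariski sheaf on~$S$.
\item\label{T:cont} Cofiltered limits of pairs $T/S$ with affine transition maps are sent to colimits.
\item\label{T:hom} We have $\chi(T/S;N)\cong\chi(\Aff^1_T/\Aff^1_S;N)$.
\end{enumerate}
In particular we have the functor
\[
\chi_V:=\chi(\FF/V;-)=i^*j_*\colon\DM(\FF)\to\DM(k),
\]
where $j$ denotes the inclusion of the generic fiber.
It is lax symmetric monoidal and preserves colimits.
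For an extension~$W$ of rank one there is a base change map $\chi_V(N)_{k_W}\to\chi_W(N)$, which is invertible if $W$ is ind-smooth over~$V$.
If $W$ is a filtered union of extensions~$W_\alpha$ of~$V$ then $\chi_W(N)=\colim\chi_{W_\alpha}(N)_{k_W}$.
\end{cns}

\begin{rmk}
\label{rmk:transfer}
Let $W$ be a henselian extension of rank one with fraction field~$K$.
Let $h\colon\Spec(K')\to\Spec(K)$ be an $\ell$-special closure and $W'$ the integral closure of~$W$ in~$K'$.
By~\ref{T:proper}, $\chi(K'/W';N)=\chi(K/W;h_*\unit\otimes N)$.
So the map $\chi(K/W;N)\to\chi(K'/W';N)$ is induced by $\unit\to h_*\unit$, which is a filtered colimit of split monomorphisms.
\end{rmk}

\begin{defn}
Let $S$ be a finitely presented $V$-scheme.
A presheaf~$\cE$ on $S$-schemes with values in~$\DM(k)$ is \emph{tubular} if it is a finitary cdh sheaf, satisfies Milnor excision, and vanishes on schemes where $\pi$ is zero or invertible.
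\end{defn}

\begin{exa}
For $N\in\DM(S_\FF)$, the presheaf $S'\mapsto\chi(S'_\FF/S';N)$ is tubular.
Indeed, its direct image to~$V$ is the cone of a map from the cohomology of~$S'$ with coefficients in~$j_!N$ to the cohomology of~$S'_\FF$ with coefficients in~$N$.
Both terms are finitary cdh sheaves with Milnor excision, by~\ref{M:six} and~\ref{M:milnor}.
Tubular presheaves are closed under cones and under tensoring with objects of~$\DM(k)$.
\end{exa}

\begin{lem}
\label{lem:test}
Let $\cE$ be tubular.
If $\cE(W)=0$ for all $\Spec(W)\to S$ with $W$ a henselian extension of~$V$ of rank one, then $\cE(S)=0$.
The same holds for the condition that $\Hm^{a,*}(\cE(-))=0$ for all $a<0$.
\end{lem}
\begin{proof}
The cdh topos of~$S$ is hypercomplete, and the henselian valuation rings form a conservative family of points~\cite[\S\,2.4]{EHIK21a}.
Applying this to $\map(P,\cE)$ for compact~$P$, we see that either condition may be checked on henselian valuation rings~$W$.
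We may assume that $\pi$ is a non-zero non-unit in~$W$.
Let $\gp=\bigcap_n\pi^nW$ and $\gq=\sqrt{\pi W}$.
Then $\cE$ vanishes on $W/\gq$, $\kappa(\gq)$, $W_\gp$ and~$\kappa(\gp)$.
Milnor excision gives $\cE(W)\cong\cE(W_\gq/\gp)$, and $W_\gq/\gp$ is a henselian extension of rank one.
\end{proof}

\begin{cor}
\label{cor:vanishing}
Let $f\colon X\to\Spec(\FF)$ be affine of finite type and $N\in\DM(X)$.
Assume $N_K=0$ for all $\Spec(K)\to X$ with $K$ the fraction field of a henselian extension of~$V$.
Then $\chi_V(f_!N)=0$.
\end{cor}
\begin{proof}
Choose an immersion $e\colon X\to\PP^n_\FF$.
By~\ref{T:proper} we have $\chi_V(f_!N)=\chi(\PP^n_\FF/\PP^n_V;e_!N)$, and Lemma~\ref{lem:test} applies.
\end{proof}

We need one computation.
A \emph{monomial extension} of~$V$ is an extension~$W$ of rank one with fraction field~$\FF(x)$, where the value of~$x$ has infinite order in~$\Gamma_W/\Gamma_V$.
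In that case $k_W=k$ and $\Gamma_W=\Gamma_V\oplus\ZZ$.

\begin{lem}
\label{lem:monomial}
For a monomial extension~$W$ and $N\in\DM(\FF)$ we have
\[
(1,[x])\colon\chi_V(N)\oplus\chi_V(N)(-1)[-1]\isoto\chi_W(N).
\]
\end{lem}
\begin{proof}
We drop $N$ from the notation.
Let $B=\FF[x^{\pm1}]$, so that the source of the map is~$\chi(B/V)$.
Consider the rings
\[
R=B\cap W,\qquad R^+=\FF[x]\cap W,\qquad R^-=\FF[x^{-1}]\cap W.
\]
They are spanned by monomials~$cx^n$, because monomials of distinct degrees have distinct values.
A monomial of non-zero degree in~$R$ has a power divisible by~$\pi$.
So $\Spec(R_k)$ is a single point, and the local ring of~$R$ at that point is~$W$.
The target of the map is therefore~$\chi(B/R)$.

We first claim that
\begin{equation}
\label{eq:MV}
\chi(B/V)\isoto\chi(B/R^+)\times_{\chi(B/R)}\chi(B/R^-).
\end{equation}
By~\ref{T:cont} we may replace $R^\pm$ by subalgebras $R_1^\pm\neq V$ generated by finitely many non-constant monomials, and $R$ by~$R_1^+R_1^-$.
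Raise the generators to powers of a common degree~$\pm n$, and let $f\in R_1^+$ and $g\in R_1^-$ be those of largest absolute value.
Then $R_1^+$, $R_1^-$ and $R_1^+R_1^-$ are finite over $V[f]$, $V[g]$ and~$V[f,g]$, respectively, and $c=fg$ lies in~$V$.
Let $S\subseteq\PP^1_V\times\PP^1_V$ be defined by $X_1Y_1=cX_0Y_0$.
It is covered by the opens $X_0\neq0$ and $Y_0\neq0$.
These are proper over $V[f]$ and~$V[g]$, and they meet in $\Spec(V[f,g])$.
Now \eqref{eq:MV} follows from~\ref{T:proper} and~\ref{T:zar}.

By \eqref{eq:MV} and symmetry it remains to show that $\chi(B/V)\to\chi(B/R^+)$ is invertible.
The Gysin triangle for $0\in\Aff^1_\FF$ reduces this to the same statement with $\Spec(B)$ replaced by~$\{0\}$ and by~$\Aff^1_\FF$.
For $\{0\}$ it is \ref{T:proper}, applied to the zero section $\Spec(V)\to\Spec(R^+)$.
For $\Aff^1_\FF$ both sides equal~$\chi_V(N)$.
On the left this is homotopy invariance, and on the right it follows from~\ref{T:hom} and the homotopy $x\mapsto tx$.
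\end{proof}

\section{Good reduction}
\label{sec:reduction}

The goal of this section is the following.

\begin{thrm}
\label{thm:reduction}
Let $V$ be inertia-free and $j\colon\Spec(\FF)\to\Spec(V)$ the generic point.
Then $\unit\cong j_*\unit$, and $j^*\colon\DM(V)^\vee\to\DM(\FF)^\omega$ is an equivalence.
\end{thrm}

\begin{rmk}
\label{rmk:tame}
A henselian valued field is \emph{tame} if every finite extension is defectless, with separable residue extension and with ramification index invertible in the residue field.
Henselian $\ell$-special fields are tame, by Ostrowski's lemma.
We use three results of Kuhlmann.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K:closed} Let $K$ be tame and $K_0\subseteq K$ relatively algebraically closed, with algebraic residue extension.
Then $K_0$ is tame, the residue fields agree, and the quotient of the value groups is torsion-free~\cite[Lemma~3.7]{Kuh16}.
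\item\label{K:stable} Let $L$ be a finitely generated valued extension of a defectless field, for which Abhyankar's inequality is an equality.
Then $L$ is defectless~\cite[Theorem~1.1]{Kuh10}.
\item\label{K:rational} Let $L$ be a finitely generated immediate extension of transcendence degree one of a tame field~$K$.
Then $L^h=K(z)^h$ for some $z\in L$, where $(-)^h$ is henselization~\cite[Theorem~1.2]{Kuh19}.
\end{enumerate}
A valuation ring is inertia-free exactly when its fraction field is tame and its value group is divisible.
\end{rmk}

\begin{lem}
\label{lem:structure}
Let $V\subseteq W$ be an extension of henselian valuation rings of rank one, with fraction fields $\FF\subseteq K$.
Assume that $\FF$ is tame, $K$ is $\ell$-special, and $\Gamma_W/\Gamma_V$ is torsion-free.
Then $W$ can be reached from~$V$, through henselian intermediate valuation rings, by iterating the following operations:
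\begin{enumerate}[(a)]
\item passing to the henselization of a monomial extension;
\item passing to an ind-smooth extension with the same value group;
\item forming filtered unions.
\end{enumerate}
\end{lem}
\begin{proof}
By~(c) we may assume that $K/\FF$ has finite transcendence degree.
Choose tuples $x$ and~$y$ in~$K$ lifting a basis of $(\Gamma_W/\Gamma_V)\otimes\QQ$ and a transcendence basis of~$k_W/k_V$.
Let $K_0$ be the algebraic closure of $\FF(x,y)$ in~$K$.
It is the filtered union of the fields~$L^h$, with $L\subseteq K_0$ finite over~$\FF(x,y)$.

The value group of such an~$L$ is finitely generated and torsion-free modulo~$\Gamma_V$, and its residue field is finitely generated over the perfect field~$k_V$.
So there are tuples $x'$ and~$y'$ in~$L$ lifting a $\ZZ$-basis and a separating transcendence basis.
By~\ref{K:stable}, the finite extension $L^h/\FF(x',y')^h$ is defectless, hence unramified.
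Thus $W\cap L^h$ is reached by finitely many steps~(a) and one step~(b), and $W\cap K_0$ is reached as well.

By~\ref{K:closed}, $K/K_0$ is immediate.
It is a finite tower of relatively algebraically closed subfields in which each step $K_i\subseteq K_{i+1}$ has transcendence degree one.
Put $W_i=W\cap K_i$.
By~\ref{K:rational}, $K_{i+1}$ is a filtered union of fields~$K_i(z)^h$.
It suffices to show that $W\cap K_i(z)$ is ind-smooth over~$W_i$.

The tame field~$K_i$ has no proper immediate algebraic extension.
So $z$ is a limit of a pseudo-Cauchy sequence $(a_\nu)$ in~$K_i$ of transcendental type.
For any polynomial in~$z$, the non-zero terms of its Taylor expansion at~$a_\nu$ then have distinct values when $\nu$ is large~\cite[\S\,2]{Kap42}.
Choosing $b_\nu\in K_i$ with the same value as $z-a_\nu$, we get
\[
W\cap K_i[z]=\bigcup_\nu W_i\bigl[(z-a_\nu)/b_\nu\bigr],
\]
an increasing union of polynomial rings.
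The ring $W\cap K_i(z)$ is a localization of this one, because the value group does not grow.
\end{proof}

\begin{prop}
\label{prop:special}
Let $W$ be a henselian valuation ring of rank one whose fraction field~$K$ is $\ell$-special.
Then $\chi_W\unit$ lies in $\Loc(\unit(n)\mid n\in\ZZ)$, and $\Hm^{*,*}(K)\to\Hm^{*,*}(\chi_W\unit)$ is bijective.
\end{prop}
\begin{proof}
Let $W'\supset\mu_\ell$ be a henselian valuation ring of rank one, with fraction field~$K'$ and residue field~$k'$.
Call it \emph{good} if it satisfies both conclusions.
Let $(x_i)$ lift an ordered basis of~$\Gamma_{W'}/\ell$.
By~\ref{M:BL} and~\cite[\S\,2]{Wad83}, lifting units makes $\Hm^{*,*}(K')$ a free $\Hm^{*,*}(k')$-module on the products $[x_{i_1}]\cdots[x_{i_r}]$ with $i_1<\dots<i_r$.
The map to $\Hm^{*,*}(\chi_{W'}\unit)$ is $\Hm^{*,*}(k')$-linear, because $\tau$ and the classes of units are defined over~$W'$.
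Goodness is therefore preserved by operation~(a), using Lemma~\ref{lem:monomial}.
It is also preserved by~(c), and by~(b) if the residue field does not change.

If $W'$ is discrete then $i^!\unit\cong\unit(-1)[-2]$.
This is~\cite[\S\,7]{Spi18} in mixed characteristic, and it follows from the Gysin isomorphism and Popescu's theorem in equal characteristic.
The resulting triangle $\unit\to\chi_{W'}\unit\to\unit(-1)[-1]$ is split by the class of a uniformizer.
So $W'$ is good.

Now let $y\subset W$ lift a transcendence basis of~$k_W$ over its prime field.
Consider the subfield of~$K$ generated by~$y$ and, in equal characteristic, one non-zero element of~$\gm_W$.
It is discretely valued.
Its algebraic closure~$\FF_0$ in~$K$ is a filtered union of henselian discretely valued fields containing~$\mu_\ell$, so $W\cap\FF_0$ is good.
By~\ref{K:closed}, this ring has residue field~$k_W$, and Lemma~\ref{lem:structure} applies to $W\cap\FF_0\subseteq W$.
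Hence $W$ is good.
\end{proof}

\begin{prop}
\label{prop:monoidal}
If $V$ is inertia-free of rank one then $\chi_V$ is symmetric monoidal.
\end{prop}
\begin{proof}
We first show that $\unit\to\chi_V\unit$ is invertible.
The $\ell$-special closure of~$\FF$ comes from an ind-\'etale extension of~$V$, and base change to its residue field is conservative.
So we may assume that $\FF$ is $\ell$-special.
As $\Gamma_V$ is divisible, we have $\Hm^{*,*}(k)=\Hm^{*,*}(\FF)$.
By Proposition~\ref{prop:special}, the cone of $\unit\to\chi_V\unit$ lies in $\Loc(\unit(n)\mid n\in\ZZ)$ and has no cohomology.
It is therefore zero.

Fix $N\in\DM(\FF)$.
For an extension~$W$ of rank one consider the product map
\[
\chi_W(\unit)\otimes\chi_V(N)_{k_W}\to\chi_W(N).
\]
It is invertible for $W=V$.
Its invertibility is preserved by the operations (a), (b) and~(c), by Lemma~\ref{lem:monomial} and Construction~\ref{cns:tube}.
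Since $\Gamma_V$ is divisible, Lemma~\ref{lem:structure} shows that it is invertible whenever $W$ is henselian with $\ell$-special fraction field.

Now consider the tubular presheaf
\[
\cE(S)=\cone\bigl(\chi(S_\FF/S;\unit)\otimes\chi_V(N)\to\chi(S_\FF/S;N)\bigr).
\]
The projection formula holds for $\Spec(k_W)\to\Spec(k)$, because $\DM(k)$ is generated by dualizable objects.
So $\cE(W)=0$ for $W$ as above.
By Remark~\ref{rmk:transfer}, $\cE(W)=0$ for every henselian extension of rank one.
By Lemma~\ref{lem:test}, $\cE(S)=0$ for every finitely presented~$S$.

Take for~$S$ a projective model of a smooth projective $f\colon X\to\Spec(\FF)$.
By~\ref{T:proper}, we have shown that $\chi_V(f_*\unit)\otimes\chi_V(N)\cong\chi_V(f_*\unit\otimes N)$.
Twists of the objects $f_*\unit$ generate~$\DM(\FF)$, so we are done.
\end{proof}

\begin{rmk}
\label{rmk:devissage}
Let $V$ be inertia-free.
Its integral closure in~$\bar\FF$ is a union of finite \'etale local $V$-algebras.
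By base change, $V_\gp$ and~$V/\gp$ are inertia-free for every prime~$\gp$.

Moreover, $V$ is a filtered union of inertia-free valuation rings of finite rank.
Indeed, let $y$ lift a transcendence basis of~$k$ over its prime field.
Take the relative algebraic closures in~$\FF$ of the subfields generated by~$y$ and finitely many further elements, and apply~\ref{K:closed}.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
In rank one, the pair $(i^*,j^*)$ is conservative, so Proposition~\ref{prop:monoidal} says that $j_*$ is symmetric monoidal.
Then $j_*$ preserves dualizable objects.
We have $j^*j_*\cong\mathrm{id}$, and $j_*j^*M\cong M\otimes j_*\unit\cong M$ for dualizable~$M$.
This proves the theorem in rank one.

In finite rank, let $\gp$ be the prime of height one.
By~\ref{M:milnor},
\[
\DM(V)^\vee\simeq\DM(V_\gp)^\vee\times_{\DM(\kappa(\gp))^\vee}\DM(V/\gp)^\vee,
\]
and $\unit_V$ is the fiber product of the direct images of the three other units.
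By induction the theorem holds for~$V/\gp$.
So $\DM(V)^\vee\simeq\DM(V_\gp)^\vee$, and $\unit_V$ is the direct image of~$\unit_{V_\gp}$.
We conclude by the case of rank one.
The general case follows from Remark~\ref{rmk:devissage} and continuity.
\end{proof}

\begin{defn}
For $V$ inertia-free we define
\[
\Psi_V\colon\DM(\FF)^\omega\xleftarrow[\sim]{\ j^*\ }\DM(V)^\vee\xrightarrow{\ i^*\ }\DM(k)^\omega,\qquad\cN_V:=\ker\Psi_V.
\]
\end{defn}

\begin{rmk}
\label{rmk:functorial}
In rank one, $\Psi_V$ is the restriction of~$\chi_V$.
The following are immediate from the definition.
\begin{enumerate}
\item $\Psi_V(M(X_\FF))=M(X_k)$ for $X$ smooth and proper over~$V$, and $\Psi_V(\tau)=\tau$.
\item $\Psi_W(M_K)=\Psi_V(M)_{k_W}$ for an inertia-free extension~$W$ with fraction field~$K$.
\item $\Psi_V=\Psi_{V/\gp}\circ\Psi_{V_\gp}$ for every prime~$\gp$ of~$V$.
\end{enumerate}
\end{rmk}

\section{Henselian points}
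\label{sec:points}

\begin{notn}
In this section $V$ is inertia-free of rank one.
Let $A\in\DM(\FF)$ be the value at~$\unit$ of the right adjoint of~$\chi_V$, and define $C$ by the triangle
\[
C\to\unit\to A.
\]
Thus $\hom(M,A)=\hom(\chi_VM,\unit)$, and $C$ measures the failure of full faithfulness.
For $g\colon T\to\Spec(\FF)$ the projection formula gives
\begin{equation}
\label{eq:A}
A^{a,b}(T)=\Hm^{a,b}(A\otimes g_*\unit)=\Hm^{a,b}(\chi_Vg_*\unit)=\Hm^{a,b}(\chi(T/V;\unit)).
\end{equation}
\end{notn}

\begin{defn}
A field extension of~$\FF$ is \emph{$V$-henselian} if it is the fraction field of a henselian extension of~$V$, of arbitrary rank.
\end{defn}

Algebraic extensions of $V$-henselian fields are $V$-henselian.
So are their relatively separably closed subfields containing~$\FF$.

\begin{thrm}
\label{thm:points}
We have $C^{*,*}(K)=0$ for every $V$-henselian field~$K$.
\end{thrm}

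The main step is the following computation.

\begin{lem}
\label{lem:schmidt}
Let $W_0$ be a henselian extension of~$V$ of rank one.
Assume that its fraction field~$K$ is $\ell$-special and of finite transcendence degree over~$\FF$.
Then $C^{*,b}(K)=0$ for $b<0$, and $\tau\colon C^{*,b}(K)\to C^{*,b+1}(K)$ is bijective for $b\geq0$.
If $K/\FF$ is algebraic then $C^{*,*}(K)=0$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:special}, the composite
\begin{equation}
\label{eq:retraction}
\Hm^{*,*}(K)\to A^{*,*}(K)=\Hm^{*,*}(\chi(K/V;\unit))\to\Hm^{*,*}(\chi(K/W_0;\unit))
\end{equation}
is bijective.
If $K/\FF$ is algebraic then $W_0$ is integral over~$V$, and the second map is bijective by~\ref{T:proper}.
This proves the last statement.

In general, let $\cZ$ be the Zariski--Riemann space of valuation rings of~$K$ containing~$V$.
It is a spectral space of finite Krull dimension.
It is the limit of the integral projective $V$-schemes~$S$ equipped with a dominant map from~$\Spec(K)$.
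A non-empty quasi-compact open $U\subseteq\cZ$ is the preimage of an open $U_S$ in some~$S$, and we set
\[
\cG_b(U)=\colim_S\map\bigl(\unit,\chi(K/U_S;\unit(b))\bigr).
\]
The transition maps are invertible by~\ref{T:proper}.
By~\ref{T:zar} and~\ref{T:cont}, $\cG_b$ is a sheaf of spectra whose stalk at~$W$ is $\map(\unit,\chi(K/W;\unit(b)))$.
Its global sections compute~$A^{*,b}(K)$.
There are three kinds of stalks.

If $\pi$ is invertible in~$W$ then the stalk is zero.

Suppose $W\subseteq W_0$, which means that $W$ lies in the closure of~$W_0$.
Then $W_0$ is the localization of~$W$ at~$\sqrt{\pi W}$, and $K=W[1/\pi]$.
By Milnor excision, the stalks at $W$ and~$W_0$ agree.

Any other $W$ is non-trivial and independent of~$W_0$, because $W_0$ has rank one.
Let $\mathfrak r$ be a prime of~$W$ containing $\gq=\sqrt{\pi W}$.
The fraction field of the henselization~$W_{\mathfrak r}^h$ is algebraic over~$K$, so it also carries a henselian extension of~$W_0$.
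It is perfect, and by Schmidt's theorem it is algebraically closed.
Theorem~\ref{thm:reduction} for~$W_{\mathfrak r}^h$ and smooth base change show that $\unit\to u_*\unit$ is invertible at~$\mathfrak r$, where $u\colon\Spec(K)\to\Spec(W)$.
As $\Spec(W/\gq)$ is a finite space, this map is invertible on~$\Spec(W/\gq)$.
The field $\kappa(\gq)$ is the residue field of~$W^h_\gq$, so it is algebraically closed too.
A second application of Theorem~\ref{thm:reduction} gives
\[
\Hm^{*,*}(\chi(K/W;\unit))=\Hm^{*,*}(W/\gq)=\Hm^{*,*}(\kappa(\gq))=\ZZ/\ell[\tau].
\]

Let $\cD_b$ be the fiber of the map from~$\cG_b$ to the direct image of its stalk at~$W_0$.
On stalks we have just seen that $\cD_b=0$ for $b<0$, and that $\tau\colon\cD_b\to\cD_{b+1}$ is invertible for $b\geq0$.
Sheaves on~$\cZ$ are hypercomplete~\cite[Theorem~3.12]{CM21}, so the same holds on global sections.
Since~\eqref{eq:retraction} is bijective, $\cD_b(\cZ)$ computes~$C^{*+1,b}(K)$.
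\end{proof}

\begin{lem}
\label{lem:bott}
Let $\theta$ be a generator of $\Hm^{0,\ell-1}(\FF)\cong\ZZ/\ell$.
Then $C[\theta^{-1}]=0$.
\end{lem}
\begin{proof}
Morphisms in $\DM(\FF)^\omega/\langle\cone\theta\rangle$ are obtained by inverting~$\theta$~\cite[Theorem~3.6]{Bal10}.
By~\ref{M:BL}, \'etale realization therefore embeds this quotient fully faithfully in the derived category of discrete $G_\FF$-modules over~$\ZZ/\ell$ (compare~\cite{HH05,SS26}).
The objects in the image have finite total cohomology.
A finite module is a summand of a module induced from an open subgroup that acts on it through an $\ell$-group, hence unipotently.
So it lies in the thick subcategory generated by permutation modules.
It follows that Artin motives generate the quotient as a thick subcategory.

The functor $\map(-,C[\theta^{-1}])$ factors through the quotient.
It vanishes on Artin motives, because $C^{*,*}(L)=0$ for finite $L/\FF$ by Lemma~\ref{lem:schmidt} and transfers.
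\end{proof}

\begin{rmk}
\label{rmk:rigidity}
Let $X$ be smooth over~$\FF$, and let $\xi\colon\Spec(L)\to X$ be a field-valued point with image~$x$.
Let $\cO_\xi$ be the colimit of the rings of \'etale neighborhoods of~$\xi$.
It is a henselian local ring whose residue field~$L'$ is the separable closure of~$\kappa(x)$ in~$L$.
For $E\in\DM(\FF)$ we have
\[
E^{*,*}(\cO_\xi)\isoto E^{*,*}(L').
\]
Indeed, as $\FF$ is perfect, $\cO_\xi$ is a filtered colimit of henselizations at rational points of smooth varieties over extensions of~$\FF$.
For those this is the rigidity theorem~\cite[Theorem~4.4]{SV96}, \cite{HY07}.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Let $W\subseteq K$ be a henselian extension of~$V$ with fraction field~$K$.
Suppose first that $W$ has rank one.
By transfers and continuity we may assume that $K$ is as in Lemma~\ref{lem:schmidt}.
Then $\tau$ acts injectively on~$C^{*,*}(K)$, while every class is killed by a power of~$\tau$ by Lemma~\ref{lem:bott}.
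So $C^{*,*}(K)=0$.

In general, let $c\in C^{*,*}(K)$.
It comes from an integral variety dominated by~$\Spec(K)$.
We may replace $K$ by a finite extension of degree prime to~$\ell$.
By~\ref{M:gabber} we may thus assume that $c$ comes from $X\setminus D$, with $X$ smooth projective and $D$ a strict normal crossings divisor.

The ring $W_1=W[1/\pi]$ is a henselian valuation ring containing~$\FF$.
Its residue field~$L$ is the fraction field of a henselian extension of~$V$ of rank one, as in the proof of Lemma~\ref{lem:test}.
The $K$-point of~$X$ extends to~$W_1$, and we let $\xi$ be the resulting $L$-point.
Since $W_1$ is henselian, $\Spec(W_1)\to X$ factors through~$\cO_\xi$.
So $c$ comes from $\cO_\xi[1/t_1\cdots t_r]$, where the $t_i$ are equations for the branches of~$D$ through~$\xi$.

By Remark~\ref{rmk:rigidity} and the case of rank one, $C^{*,*}$ vanishes on each $\cO_\xi/(t_i\mid i\in I)$, for $I\subseteq\{1,\dots,r\}$.
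By the Gysin triangles it vanishes on $\cO_\xi[1/t_1\cdots t_r]$.
Hence $c=0$.
\end{proof}

We will also need a bound.

\begin{lem}
\label{lem:bound}
We have $C^{a,b}(X)=0$ for all smooth $X/\FF$ and all $a<0$.
\end{lem}
\begin{proof}
This holds for~$\unit$ in place of~$C$ by~\ref{M:BL}, so it suffices to prove it for~$A$.
Let $W$ be a henselian extension of rank one.
By Remark~\ref{rmk:transfer} and Proposition~\ref{prop:special}, $\Hm^{a,b}(\chi_W\unit)$ embeds in the motivic cohomology of a field, so it vanishes for $a<0$.
For projective~$X$ the claim now follows from~\eqref{eq:A}, \ref{T:proper} and Lemma~\ref{lem:test}.
The Gysin triangles extend it to complements of strict normal crossings divisors, since a stratum~$D_I$ contributes $A^{a-|I|,b-|I|}(D_I)$.
By~\ref{M:gabber} and transfers it holds for all function fields.
The coniveau spectral sequence then gives it for all smooth~$X$.
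\end{proof}

\section{Descent}
\label{sec:descent}

\begin{notn}
In this section $V$ and $V_1,\dots,V_m$ are inertia-free valuation rings of rank one with the same fraction field~$\FF$.
Smooth and \'etale morphisms are separated and of finite type.
\end{notn}

\begin{defn}
An \'etale map $Y\to X$ of $\FF$-schemes is a \emph{$V$-cover} if $Y(K)\to X(K)$ is surjective for every $V$-henselian field~$K$.
For any \'etale $Y\to X$ with $X$ smooth, we let $\check C(Y/X)$ be the \v Cech nerve and put
\[
\tilde M(Y/X):=\cone\bigl(M(\check C(Y/X))\to M(X)\bigr)\in\DM(\FF).
\]
\end{defn}

\begin{thrm}
\label{thm:descent}
Let $X$ be smooth and $Y\to X$ \'etale.
Assume that $Y(K)\to X(K)$ is surjective whenever $K$ is $V_i$-henselian for all~$i$.
Then
\[
\tilde M(Y/X)\in\Loc(\cN_{V_1}\cup\dots\cup\cN_{V_m}).
\]
\end{thrm}

We will use $m=1$ in Section~\ref{sec:localization} and $m=2$ in Section~\ref{sec:strata}.
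The proof needs two properties of $V$-henselian fields.

\begin{lem}
\label{lem:compact}
Let $X$ be a noetherian $\FF$-scheme and $(Y_i\to X)_i$ a family of maps of finite type.
Suppose that every point of~$X$ with values in a $V$-henselian field lifts to some~$Y_i$.
Then a finite subfamily has the same property.
\end{lem}
\begin{proof}
We may assume $X$ is affine.
If the claim fails, choose for each finite set~$J$ of indices a $V$-henselian field~$K_J$ and a point $x_J\in X(K_J)$ lifting to no $Y_i$ with $i\in J$.
Take an ultrafilter that contains $\{J\mid i\in J\}$ for every~$i$.
The ultraproduct of the~$K_J$ is $V$-henselian, and by \L o\'s's theorem the point~$(x_J)$ lifts to no~$Y_i$.
This is a contradiction.
\end{proof}

\begin{lem}
\label{lem:going-down}
Let $K'/K$ be a finite Galois extension of fields over~$\FF$.
If $K'$ is $V$-henselian then so is~$K$.
\end{lem}
\begin{proof}
Let $W'$ be a henselian extension of~$V$ with fraction field~$K'$, and let $W''$ be the ring generated by its conjugates.
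Then $W''$ is henselian and Galois invariant, so $W''\cap K$ is henselian.
If it dominates~$V$ we are done.
Otherwise it contains~$\FF$.

In that case the conjugates of~$W'$ induce finitely many non-trivial henselian valuation rings on~$k_{W''}$ that together generate this field.
Two of them are independent, since the overrings of a valuation ring are totally ordered.
By Schmidt's theorem, $k_{W''}$ is separably closed.
It is finite over the residue field~$L$ of $W''\cap K$.
By the Artin--Schreier theorem, $L$ is separably closed or real closed.

In both cases $L$ is $V$-henselian.
In the first, any extension of~$V$ will do.
In the second, the henselian ring~$V$ is convex for the ordering induced on~$\FF$, and its convex hull in~$L$ is a henselian extension~\cite[\S\,4.3]{EP05}.
Composing with $W''\cap K$ shows that $K$ is $V$-henselian.
\end{proof}

\begin{cns}
Let $G$ be a finite group.
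Recall that $\DPerm(G;\ZZ/\ell)^\omega$ is the bounded homotopy category of summands of finitely generated permutation modules.
For a finite $G$-set~$T$, let
\[
\kos(T)=\bigl(\cdots\to\textstyle\bigwedge^2\ZZ/\ell(T)\to\ZZ/\ell(T)\to\ZZ/\ell\bigr)
\]
be the Koszul complex of the augmentation.
Its terms restrict to permutation modules over an $\ell$-Sylow subgroup, so it is an object of~$\DPerm(G;\ZZ/\ell)^\omega$.
Wedging with $t\in T$ is a contraction that is equivariant for the stabilizer of~$t$.

Now let $K$ be a field.
For each finite quotient~$G$ of the absolute Galois group~$G_K$ there is a tt-functor $\DPerm(G;\ZZ/\ell)^\omega\to\DM(K)^\omega$.
It sends $\ZZ/\ell(T)$ to the motive of the \'etale $K$-scheme~$T$, and it is compatible with inflation and restriction~\cite{BG23}.
For each \'etale $K$-scheme~$T$ we thus obtain $\kos(T)\in\DM(K)^\omega$, whose pullback to~$T$ is zero.
\end{cns}

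\begin{prop}
\label{prop:koszul}
Let $K/\FF$ be a field extension and $Y$ an \'etale $K$-scheme.
Assume that $Y$ has a point in every extension of~$K$ that is $V_i$-henselian for all~$i$.
Then $\DM(K)^\omega$ is generated as a tt-ideal by $M(Y)$ and the objects~$\kos(T)$, where $T\to\Spec(K)$ is a $V_i$-cover for some~$i$.
\end{prop}
\begin{proof}
Otherwise some prime~$\cP$ contains all these objects.
We first find closed subgroups $H\trianglelefteq H'\leq G_K$, with $H'/H$ abelian and killed by~$\ell$, such that for all finite $G_K$-sets~$T$,
\begin{equation}
\label{eq:section}
\kos(T)\in\cP\ \Rightarrow\ T^H\neq\emptyset,\qquad M(T)\in\cP\ \Rightarrow\ T^{H'}=\emptyset.
\end{equation}

Let $G$ be a finite quotient of~$G_K$.
By~\cite{BG25a}, every prime of $\DPerm(G;\ZZ/\ell)^\omega$ is pulled back from $\Db(\ZZ/\ell[N_G(H)/H])$ along modular $H$-fixed points, for some $\ell$-subgroup~$H$ (see also~\cite[\S\,8]{Gal25}).
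This functor acts termwise on complexes and sends $\ZZ/\ell(T)$ to~$\ZZ/\ell(T^H)$.
By Quillen's stratification theorem (see~\cite{Bal16}), we may further restrict to an elementary abelian subgroup $H'/H$ of $N_G(H)/H$.
If $T^H=\emptyset$ then the image of~$\kos(T)$ in $\Db(\ZZ/\ell[H'/H])$ vanishes in degree one, so it has $\unit$ as a summand.
If $T^{H'}\neq\emptyset$ then the image of~$\ZZ/\ell(T)$ has $\unit$ as a summand.
Applying this to the preimage of~$\cP$ gives a pair $(H,H')$ in~$G$ that satisfies~\eqref{eq:section} for all finite $G$-sets.
Such pairs form a finite non-empty set, and they map to such pairs in quotients of~$G$.
An element of the inverse limit over~$G$ gives the required subgroups of~$G_K$.

Let $L\subseteq K^{\mathrm{sep}}$ be the fixed field of~$H$.
We claim that $L$ is $V_i$-henselian for each~$i$.
Suppose not, and let $K'/K$ be any $V_i$-henselian extension.
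The separable closure of~$K$ in~$K'$ is $V_i$-henselian, so it does not embed in~$L$ over~$K$.
Hence one of its finite subextensions does not embed in~$L$.
By Lemma~\ref{lem:compact}, finitely many such finite extensions form a $V_i$-cover~$T$.
Then $\kos(T)\in\cP$ and $T^H=T(L)=\emptyset$, which contradicts~\eqref{eq:section}.

Finitely generated subgroups of $H'/H$ are finite.
So there is a subgroup $H\leq H_1\leq H'$ with $H_1/H$ finite and $Y^{H_1}=Y^{H'}$.
By Lemma~\ref{lem:going-down}, the fixed field of~$H_1$ is $V_i$-henselian for all~$i$.
Thus $Y^{H'}\neq\emptyset$, which again contradicts~\eqref{eq:section}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let $Q\in\DM(X)$ be the cone of $M_X(\check C(Y/X))\to\unit$.
It satisfies $Q\otimes M_X(Y)=0$.
We may assume that $f\colon X\to\Spec(\FF)$ has pure dimension, and then $\tilde M(Y/X)$ is a twist and shift of~$f_!Q$.
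By localization and noetherian induction it suffices to prove the following.
Every integral closed subscheme of~$X$ has a dense affine open $g\colon U\to\Spec(\FF)$ such that $g_!(Q_U)\in\Loc(\bigcup_i\cN_{V_i})$.

Let $K$ be the function field of the subscheme.
By Proposition~\ref{prop:koszul}, $\unit$ lies in the tt-ideal generated by $M(Y_K)$ and finitely many $\kos(T_j)$, where each $T_j$ is a $V_{i(j)}$-cover.
By continuity, for small~$U$, these data spread out to finite \'etale maps $T_{j,U}\to U$ and objects $N_j\in\DM(U)^\omega$ such that
\[
N_j|_{T_{j,U}}=0\qquad\text{and}\qquad\unit\in\langle M_U(Y_U),N_1,N_2,\dots\rangle.
\]
Apply Lemma~\ref{lem:compact} to the family consisting of~$T_{j,U}$ and all proper closed subschemes of~$U$.
It shows that $T_{j,U}\to U$ is a $V_{i(j)}$-cover after shrinking~$U$.
Then $N_j$ vanishes at all $V_{i(j)}$-henselian points.
By Corollary~\ref{cor:vanishing}, the compact object $g_!(N_j\otimes P)$ lies in~$\cN_{V_{i(j)}}$ for every $P\in\DM(U)^\omega$.

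Tensoring the displayed relation with~$Q_U$ shows that $Q_U$ lies in the localizing subcategory generated by the objects $N_j\otimes P$.
It remains to apply~$g_!$.
\end{proof}

\section{The localization theorem}
\label{sec:localization}

\begin{thrm}
\label{thm:rank-one}
Let $V$ be inertia-free of rank one.
The following subcategories of~$\DM(\FF)$ coincide:
\begin{enumerate}[(i)]
\item the kernel of~$\chi_V$;
\item $\Loc(\cN_V)$;
\item the localizing subcategory~$\cC$ generated by the twists of $\tilde M(Y/X)$, for $V$-covers $Y\to X$ of smooth schemes.
\end{enumerate}
Moreover, the functor $\DM(\FF)^\omega/\cN_V\to\DM(k)^\omega$ is fully faithful.
\end{thrm}
\begin{proof}
By Theorem~\ref{thm:descent} we have $\cC\subseteq\Loc(\cN_V)\subseteq\ker\chi_V$.
The $V$-covers are stable under base change and composition.
So $\cC$ is a $\otimes$-ideal, and the $V$-covers and finite disjoint unions define a topology on smooth $\FF$-schemes.
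We claim that $C\in\cC$.

For $E\in\DM(\FF)$ and $b\in\ZZ$, consider the presheaf of spectra
\[
E_b\colon X\mapsto\map(M(X),E(b)).
\]
Let $\lambda$ be the left adjoint of $E\mapsto E_0$.
If $E$ is right orthogonal to~$\cC$ then $E_0$ satisfies \v Cech descent for $V$-covers, so it is a sheaf~\cite[A.3.3.1]{Lur18}.

On the other hand, let $c\in C^{a,b}(X)$.
By Theorem~\ref{thm:points} and Remark~\ref{rmk:rigidity}, every $V$-henselian point of~$X$ has an \'etale neighborhood on which $c$ vanishes.
By Lemma~\ref{lem:compact}, $c$ vanishes on a $V$-cover.
So the homotopy sheaves of~$C_b$ are zero.
By Lemma~\ref{lem:bound}, $C_b$ is coconnective, hence its sheafification is zero.
Therefore $\map(\lambda(C_b),E)=0$ for all $E\in\cC^\perp$, which means that $\lambda(C_b)\in\cC$.

Every motivic spectrum is the colimit of the desuspended suspension spectra of its levels.
So the free $\Hm\ZZ/\ell$-module on the spectrum underlying~$C$ is $\colim_b\lambda(C_b)(-b)$, and it lies in~$\cC$.
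All terms of the bar resolution of~$C$ lie in the $\otimes$-ideal generated by this free module.
This proves the claim.

If $\chi_V(E)=0$ then $E\otimes A=0$ by the projection formula, and so $E\cong E\otimes C\in\cC$.
Thus the three subcategories agree.
Finally, $A$ is right orthogonal to~$\cN_V$ and the fiber of $\unit\to A$ lies in~$\Loc(\cN_V)$.
So $A$ is the finite localization of~$\unit$ away from~$\cN_V$, and for compact~$M$ we get
\[
\hom_{\DM(\FF)^\omega/\cN_V}(M,\unit)=\hom(M,A)=\hom(\Psi_VM,\unit).
\]
Full faithfulness follows by duality.
\end{proof}

\begin{lem}
\label{lem:generation}
Let $V$ be inertia-free of rank one.
The image of~$\Psi_V$ generates $\DM(k)^\omega$ as a thick subcategory.
\end{lem}
\begin{proof}
The thick subcategory~$\cT$ generated by the image is closed under twists and duals.
We show by induction on the dimension that $g_!\unit\in\cT$ for every variety $g\colon Y\to\Spec(k)$.
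By localization, \ref{M:gabber} and transfers, we may assume that $Y$ is smooth, projective and connected.

Choose a dense open $h\colon U\to\Spec(k)$ in~$Y$ that is the special fiber of a smooth affine $V$-scheme.
Embed the latter as an open subscheme in a projective $V$-scheme~$S$, with generic fiber $f\colon S_\FF\to\Spec(\FF)$.
By smooth base change, $i^*j_*\unit\in\DM(S_k)$ restricts to~$\unit$ on~$U$.
So the canonical map $h_!\unit\to h_*\unit$ factors through $\chi(S_\FF/S;\unit)=\Psi_V(f_*\unit)$.
It is therefore zero in $\DM(k)^\omega/\cT$.

The same map factors as $h_!\unit\to g_!\unit=g_*\unit\to h_*\unit$.
The first arrow is invertible modulo~$\cT$ by induction.
So is the second, which is dual to the first up to a twist and shift.
Hence $g_!\unit\in\cT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In rank one, combine Theorem~\ref{thm:rank-one} and Lemma~\ref{lem:generation}.
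Verdier quotients up to idempotent completion are stable under composition and filtered colimits.
The general case thus follows from Remarks~\ref{rmk:devissage} and~\ref{rmk:functorial}.
\end{proof}

\begin{cor}
\label{cor:open}
For $V$ inertia-free, $\psi_V=\Spc(\Psi_V)$ is a homeomorphism from~$\cS(k)$ onto $U_V=\{\cP\in\cS(\FF)\mid\cN_V\subseteq\cP\}$.
It identifies the idempotent completions of the local categories.
In particular, it preserves periods in the sense of~\cite{Gal25}.
\end{cor}
\begin{proof}
This follows from Theorem~\ref{thm:main} and~\cite[\S\,3]{Bal05}.
\end{proof}

\section{Valuative stratification}
\label{sec:strata}

\begin{notn}
Unless stated otherwise, $\FF$ is now algebraically closed.
As in the proof of Lemma~\ref{lem:bott}, we have $\DM(\FF)^\omega/\langle\cone\tau\rangle\simeq\Db(\ZZ/\ell)$.
So $\cP_\et$ is the only prime containing~$\cone\tau$.
It is preserved by every~$\psi_V$, because $\Psi_V(\tau)=\tau$.
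\end{notn}

\begin{rmk}
\label{rmk:reduction}
Remark~\ref{rmk:functorial} has the following consequences.
\begin{enumerate}
\item If $V\subseteq V'$ then $U_V=\psi_{V'}(U_{V/\gm_{V'}})\subseteq U_{V'}$.
\item Let $\FF_0\subseteq\FF$ be algebraically closed and $M\in\DM(\FF_0)^\omega$.
Then $M_\FF\in\cN_V$ if and only if $M\in\cN_{V\cap\FF_0}$.
Indeed, base change from an algebraically closed field is conservative on compact objects, by continuity and the Nullstellensatz.
\end{enumerate}
If $\FF_0$ has finite transcendence degree over its prime field then $V\cap\FF_0$ has finite rank.
\end{rmk}

To separate the subspaces~$U_V$ we use \'etale covers of curves.

\begin{lem}
\label{lem:divisible}
Let $Y\to X$ be a finite \'etale Galois cover of smooth connected varieties, with group~$G$.
Let $c\in\Hm^{a,1}(X)$ with $a\leq2$, and assume that its \'etale class comes from~$\Hm^a(G;\mu_\ell)$.
Then $c$ is divisible by~$\tau$ in every quotient of~$\DM(\FF)$ by a localizing ideal containing~$\tilde M(Y/X)$.
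\end{lem}
\begin{proof}
Write $\check C=\check C(Y/X)$.
Then $\Hm^{a,0}(\check C)=\Hm^a(G;\ZZ/\ell)$, and $\check C$ has the same \'etale cohomology as~$X$.
So there is $c_0\in\Hm^{a,0}(\check C)$ such that $\tau c_0$ and~$c$ have the same \'etale class.
By~\ref{M:BL} they agree on~$\check C$.
\end{proof}

\begin{prop}
\label{prop:disjoint}
If $V,V'\in\Val(\FF)$ are incomparable then $U_V\cap U_{V'}=\{\cP_\et\}$.
\end{prop}
\begin{proof}
The two rings remain incomparable on some algebraically closed subfield of finite transcendence degree.
By Remark~\ref{rmk:reduction}(2) we may thus assume that they have finite rank.
By Remark~\ref{rmk:reduction}(1) we may pass to the residue field of the ring they generate, where they are independent, and then replace them by their coarsenings of rank one.
So let $V\neq V'$ have rank one.

Let $E$ be an elliptic curve over~$\FF$.
Let $K$ be a field with henselian valuation rings $W$ and~$W'$ that extend $V$ and~$V'$.
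The ring~$W''$ they generate contains~$\FF$, so it differs from both.
By Schmidt's theorem its residue field is separably closed, and $W''$ is strictly henselian.
Hence $E(K)=E(W'')$ is $\ell$-divisible.
This shows that Theorem~\ref{thm:descent} applies to $V$, $V'$ and the cover $\ell\colon E\to E$.

The map $\Hm^*(E[\ell];\ZZ/\ell)\to\Hm^*_\et(E;\ZZ/\ell)$ is surjective, as the target is generated in degree one.
By Lemma~\ref{lem:divisible}, the class of the origin $M(E)\to\unit(1)[2]$ is divisible by~$\tau$ modulo $\Loc(\cN_V\cup\cN_{V'})$.
But this class is a split epimorphism.
So $\tau$ is invertible in the quotient, and every prime containing $\cN_V$ and~$\cN_{V'}$ contains~$\cone\tau$.
\end{proof}

Recall the weight complex functor~$t$ from $\DM(\FF)^\omega$ to the bounded homotopy category of Chow motives with $\ZZ/\ell$-coefficients.
It is a conservative tt-functor~\cite{Bon11,Aok20}.

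\begin{prop}
\label{prop:core}
The image of $\Spc(t)$ contains all closed points of~$\cS(\FF)$, and it is contained in the core~$\cS^\circ(\FF)$.
\end{prop}
\begin{proof}
The first claim follows from conservativity~\cite[Theorem~1.2]{Bal18}.
The image avoids~$\cP_\et$ because $t(\tau)=0$.
Now let $V\neq\FF$.
We will find a smooth projective curve~$X$ and a map $a\colon\unit[1]\to M(X)$ that is a split monomorphism modulo~$\cN_V$.
This suffices.
Indeed, $t(a)=0$ for degree reasons, so no prime of the form $t^{-1}(\cQ)$ can contain~$\cN_V$.

By Remark~\ref{rmk:reduction} we may assume that $V$ has rank one.
Let $0\neq\pi\in\gm_V$ and put
\[
f_1=\frac{x}{x-\pi},\qquad f_2=\frac{x-1}{x-1-\pi}.
\]
Let $X$ and~$Y$ be the smooth projective curves with function fields $\FF(x,\sqrt[\ell]{f_1f_2})$ and $\FF(x,\sqrt[\ell]{f_1},\sqrt[\ell]{f_2})$.
The divisors of $f_1$ and~$f_2$ are disjoint, so $Y\to X$ is a connected \'etale $\mu_\ell$-torsor.

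This torsor is a $V$-cover.
Closed points of~$X$ lift because they are rational.
For a $V$-henselian point over the generic point, either $|x|\geq1$ and $f_1$ is a $1$-unit, or $|x|<1$ and $f_2$ is a $1$-unit.
In both cases the point lifts by Hensel's lemma.

Let $b\colon M(X)\to\unit(1)[1]$ be the non-zero class of the torsor.
By duality, $\hom(\unit[1],M(X))=\Hm^1_\et(X;\mu_\ell)$, and composition with~$b$ is given by the Weil pairing.
So there is~$a$ with $ba=\tau$.
By Lemma~\ref{lem:divisible} and Theorem~\ref{thm:rank-one}, we have $b=\tau b_0$ modulo~$\cN_V$, for some $b_0\colon M(X)\to\unit[1]$.
In this quotient, $\tau\neq0$ and the endomorphism ring of~$\unit$ is~$\ZZ/\ell$, by Theorem~\ref{thm:main}.
Thus $\tau b_0a=\tau$ forces $b_0a=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strata}]
Part~(3) is Proposition~\ref{prop:core}.
Let $\cP\neq\cP_\et$.
By Proposition~\ref{prop:disjoint}, the rings~$V$ with $\cP\in U_V$ form a chain, which contains~$\FF$.
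Let $\nu(\cP)\in\Val(\FF)$ be their intersection.

We claim that $\cP\in U_{\nu(\cP)}$.
Any $M\in\cN_{\nu(\cP)}$ is defined over an algebraically closed subfield~$\FF_0$ of finite transcendence degree.
As $\nu(\cP)\cap\FF_0$ has finite rank, it equals $V\cap\FF_0$ for some $V$ in the chain.
By Remark~\ref{rmk:reduction}(2), $M\in\cN_V\subseteq\cP$.
This proves the claim, and so
\[
\cP\in U_V\quad\Longleftrightarrow\quad\nu(\cP)\subseteq V.
\]
By Remark~\ref{rmk:reduction}(1), the fiber of~$\nu$ over~$V$ is $\psi_V(\cS^\circ(k_V))$.
This is part~(2).
By part~(3) for the residue fields, the map
\begin{equation}
\label{eq:nu}
\nu\colon\cS(\FF)\setminus\{\cP_\et\}\to\Val(\FF)
\end{equation}
is surjective.
Hence $U_V\subseteq U_{V'}$ implies $V\subseteq V'$.
The rest of part~(1) is Remark~\ref{rmk:reduction}(1) and Proposition~\ref{prop:disjoint}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
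The surjection~\eqref{eq:nu} is equivariant for field automorphisms.

(1) Let $\FF$ be any field.
For a finite Galois extension~$L/\FF$, the non-empty fibers of $\cS(L)\to\cS(\FF)$ are Galois orbits~\cite[Theorem~3.14]{Bal16}.
Purely inseparable extensions do not change~$\DM$~\cite{CD15}.
In the limit, the non-empty fibers of $\cS(\bar\FF)\to\cS(\FF)$ are orbits under $\Aut(\bar\FF/\FF)$.
So~\eqref{eq:nu} descends to a surjection from a subset of~$\cS(\FF)$ onto~$\Val(\FF)$.

If $\FF$ is uncountable then a transcendence basis~$B$ over the prime field has cardinality~$|\FF|$.
For every subset $B'\subseteq B$ there is a valuation, trivial on the prime field, that is positive on~$B'$ and negative on $B\setminus B'$.
Hence $|\cS(\FF)|\geq2^{|\FF|}$.
Conversely, $\DM(\FF)^\omega$ has at most $|\FF|$ isomorphism classes of objects, so it has at most $2^{|\FF|}$ primes.

(2) Let $\sigma\in\Aut(\FF)$ and suppose $y=\sigma(x)\neq x$.
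The ring $\ZZ[1/\ell,x,y,1/(x-y)]$ is a finitely generated domain of characteristic zero, so it maps to some finite prime field.
Let $V\in\Val(\FF)$ dominate its localization at the kernel.
There is an integer~$n$ with $x-n\in\gm_V$ and $y-n\notin\gm_V$.
So $\sigma(V)\neq V$, and $\sigma$ moves every point of~$\nu^{-1}(V)$.

(3) The field~$k$ is the residue field of a complete discrete valuation ring of characteristic zero and cardinality~$|\CC|$.
The algebraic closure of its fraction field is isomorphic to~$\CC$.
So $k=k_V$ for some $V\in\Val(\CC)$ with $V\neq\CC$, and $U_V$ is a proper subspace by Proposition~\ref{prop:core}.
\end{proof}

\begin{rmk}
\label{rmk:core}
Theorem~\ref{thm:strata} reduces the problem of finding all points of~$\cS(\FF)$ to the cores of the residue fields.
By Proposition~\ref{prop:core}, each core contains the points that come from complexes of Chow motives.
We do not know whether it contains others.
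Valuations of residue characteristic~$\ell$ are outside the scope of our method, and in characteristic zero they are a natural place to look.
The basic open case is $\bar\FF_q$, which has no non-trivial valuations at all.
\end{rmk}

\begin{thebibliography}{EHIK21b}

\bibitem[AGV22]{AGV22}
J.~Ayoub, M.~Gallauer and A.~Vezzani, \emph{The six-functor formalism for rigid analytic motives}, Forum Math. Sigma 10 (2022).

\bibitem[Aok20]{Aok20}
K.~Aoki, \emph{The weight complex functor is symmetric monoidal}, Adv. Math. 368 (2020).

\bibitem[Ayo07]{Ayo07}
J.~Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II}, Ast\'erisque 314, 315 (2007).

\bibitem[Bac18]{Bac18}
T.~Bachmann, \emph{Motivic and real \'etale stable homotopy theory}, Compos. Math. 154 (2018).

\bibitem[Bal05]{Bal05}
P.~Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005).

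\bibitem[Bal10]{Bal10}
P.~Balmer, \emph{Spectra, spectra, spectra: tensor triangular spectra versus Zariski spectra of endomorphism rings}, Algebr. Geom. Topol. 10 (2010).

\bibitem[Bal16]{Bal16}
P.~Balmer, \emph{Separable extensions in tensor-triangular geometry and generalized Quillen stratification}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[Bal18]{Bal18}
P.~Balmer, \emph{On the surjectivity of the map of spectra associated to a tensor-triangulated functor}, Bull. Lond. Math. Soc. 50 (2018).

\bibitem[BG22]{BG22}
P.~Balmer and M.~Gallauer, \emph{Three real Artin--Tate motives}, Adv. Math. 406 (2022).

\bibitem[BG23]{BG23}
P.~Balmer and M.~Gallauer, \emph{Permutation modules, Mackey functors, and Artin motives}, in: Representations of algebras and related structures, EMS Press, 2023.

\bibitem[BG25a]{BG25a}
P.~Balmer and M.~Gallauer, \emph{The geometry of permutation modules}, Invent. Math. 241 (2025).

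\bibitem[BG25b]{BG25b}
P.~Balmer and M.~Gallauer, \emph{The spectrum of Artin motives}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem[Bon11]{Bon11}
M.~Bondarko, \emph{$\ZZ[1/p]$-motivic resolution of singularities}, Compos. Math. 147 (2011).

\bibitem[CD15]{CD15}
D.-C.~Cisinski and F.~D\'eglise, \emph{Integral mixed motives in equal characteristic}, Doc. Math., Extra vol. Merkurjev (2015).

\bibitem[CD19]{CD19}
D.-C.~Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CM21]{CM21}
D.~Clausen and A.~Mathew, \emph{Hyperdescent and \'etale $K$-theory}, Invent. Math. 225 (2021).

\bibitem[EHIK21a]{EHIK21a}
E.~Elmanto, M.~Hoyois, R.~Iwasa and S.~Kelly, \emph{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. 379 (2021).

\bibitem[EHIK21b]{EHIK21b}
E.~Elmanto, M.~Hoyois, R.~Iwasa and S.~Kelly, \emph{Milnor excision for motivic spectra}, J. Reine Angew. Math. 779 (2021).

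\bibitem[EP05]{EP05}
A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[ES21]{ES21}
E.~Elmanto and J.~Shah, \emph{Scheiderer motives and equivariant higher topos theory}, Adv. Math. 382 (2021).

\bibitem[Gal19]{Gal19}
M.~Gallauer, \emph{tt-geometry of Tate motives over algebraically closed fields}, Compos. Math. 155 (2019).

\bibitem[Gal25]{Gal25}
M.~Gallauer, \emph{Periods in equivariant and motivic contexts}, with appendices by I.~Dell'Ambrogio and by M.~Gallauer and S.~K.~Miller, arXiv:2511.14325.

\bibitem[HH05]{HH05}
C.~Haesemeyer and J.~Hornbostel, \emph{Motives and etale motives with finite coefficients}, $K$-Theory 34 (2005).

\bibitem[Hoy14]{Hoy14}
M.~Hoyois, \emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. 14 (2014).

\bibitem[HS23]{HS23}
D.~Hansen and P.~Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023).

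\bibitem[HY07]{HY07}
J.~Hornbostel and S.~Yagunov, \emph{Rigidity for Henselian local rings and $\Aff^1$-representable theories}, Math. Z. 255 (2007).

\bibitem[IT14]{IT14}
L.~Illusie and M.~Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, Ast\'erisque 363--364 (2014).

\bibitem[Kap42]{Kap42}
I.~Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. 9 (1942).

\bibitem[KK09]{KK09}
H.~Knaf and F.-V.~Kuhlmann, \emph{Every place admits local uniformization in a finite extension of the function field}, Adv. Math. 221 (2009).

\bibitem[Kuh10]{Kuh10}
F.-V.~Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[Kuh16]{Kuh16}
F.-V.~Kuhlmann, \emph{The algebra and model theory of tame valued fields}, J. Reine Angew. Math. 719 (2016).

\bibitem[Kuh19]{Kuh19}
F.-V.~Kuhlmann, \emph{Elimination of ramification II: henselian rationality}, Israel J. Math. 234 (2019).

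\bibitem[Lev00]{Lev00}
M.~Levine, \emph{Inverting the motivic Bott element}, $K$-Theory 19 (2000).

\bibitem[Lur18]{Lur18}
J.~Lurie, \emph{Spectral algebraic geometry}, book draft, 2018.

\bibitem[Sch26]{Sch26}
J.~P.~Schemeil, \emph{The motivic tt-geometry of real quadrics}, arXiv:2603.26492.

\bibitem[Spi18]{Spi18}
M.~Spitzweck, \emph{A commutative $\PP^1$-spectrum representing motivic cohomology over Dedekind domains}, M\'em. Soc. Math. Fr. 157 (2018).

\bibitem[SS26]{SS26}
J.~P.~Schemeil and F.~Sparks, \emph{Tate and Artin--Tate motivic tensor-triangular geometry}, arXiv:2610.40806.

\bibitem[SV96]{SV96}
A.~Suslin and V.~Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).

\bibitem[Vis24]{Vis24}
A.~Vishik, \emph{Isotropic and numerical equivalence for Chow groups and Morava $K$-theories}, Invent. Math. 237 (2024).

\bibitem[Vis25]{Vis25}
A.~Vishik, \emph{The Balmer spectrum of Voevodsky motives and pure symbols}, arXiv:2509.00584.

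\bibitem[Voe11]{Voe11}
V.~Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem[Wad83]{Wad83}
A.~R.~Wadsworth, \emph{$p$-Henselian fields: $K$-theory, Galois cohomology, and graded Witt rings}, Pacific J. Math. 105 (1983).

\end{thebibliography}

\end{document}
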